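\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\gs}{g_{\mathbb{S}}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{Existence and second-order quadrupole estimates
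       for slowly rotating relativistic stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a static, spherically symmetric perfect fluid star of finite
radius can be set into slow rigid rotation, however strong its
gravitational field. For a large class of equations of state it belongs to
a locally unique one-parameter family of stationary, asymptotically flat
solutions of the Einstein--Euler equations. We then write the quadrupole
moment of these solutions, to second order in the angular velocity, as an
integral of first-order quantities, and we prove that it always exceeds the
Kerr value $J^2/M$. Consequently none of these rotating stars is a source
for the Kerr metric.
\end{abstract}

\maketitle

\section{Motivation and statement of the results}

Static stars in general relativity are governed by ordinary differential
equations and are well understood; see for example \cite{RS}. Much less is
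known once the star rotates. This article concerns two old questions. Do
rotating perfect fluid stars exist away from the Newtonian regime? Can such
a star have the Kerr metric as its exterior? We answer the first
affirmatively and, for slow rigid rotation, the second negatively. After
fixing notation and reviewing earlier work, we state the results on page
\pageref{mainthm}.

\subsection*{Basic definitions and notation}
We use geometric units and work on $\R\times\R^3$ with coordinates $(t,x)$.
The polar and azimuthal angles about the $x^3$-axis are $\theta$ and $\phi$,
the round metric on the unit sphere is $\gs$, and $s:=\log\abs{x}$. A prime
always means $d/ds$, and a superscript $\circ$ marks a trace-free part. For
a metric $G$ we write $\Ein[G]$ for the Einstein tensor and
$\Kcal_G\chi:=\frac12L_{\chi^\sharp}G$ for the symmetrized covariant
derivative of a $1$-form $\chi$.

A tensor field is called \emph{invariant} if it is preserved by
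translations in $t$, by rotations in $\phi$, by the reflection
$x^3\mapsto-x^3$, and by the reflection $(t,\phi)\mapsto(-t,-\phi)$. We fix
$q>3$ and $\tau\in(1/2,1)$, and we let $\Xcal^j_\kappa$ be the space of
invariant fields $F$, of a type clear from context, for which
\begin{equation}
  \norm{F}_{j,\kappa}:=\sum_{i=0}^j
  \norm{(1+\abs{x})^{i-\kappa-3/q}\,\partial^iF}_{L^q(\R^3)}<\infty .
\end{equation}
Elements of $\Xcal^2_{-\tau}$ are $C^1$, with $F=O(\abs{x}^{-\tau})$ and
$\partial F=O(\abs{x}^{-1-\tau})$. A field has \emph{degree $\ell$} if it
lies in the isotypic component of the $(2\ell+1)$-dimensional
representation of $SO(3)$.

An \emph{equation of state} gives the energy density $\rho$ and the
pressure $p$ in terms of the logarithmic enthalpy $\eta\in\R$. We assume
throughout that
\begin{equation}\label{eos}
\begin{gathered}
  \rho\text{ is nondecreasing and locally Lipschitz on }\R,\quad
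  \rho\in C^1(0,\infty),\quad \rho^{-1}(0)=(-\infty,0],\\
  dp/d\eta=\rho+p,\qquad p(0)=0 .
\end{gathered}
\end{equation}
This covers the ideal Fermi gas and the polytropes with adiabatic exponent
in $(1,2]$.

Fix $\eta_c>0$ and a ball $B\subset\R^3$ centered at the origin. Given
$\Omega\in\R$ and an invariant Lorentzian metric $G$ for which
$\xi:=\partial_t+\Omega\partial_\phi$ is timelike over $\overline B$, set
$\abs{\xi}^2:=-G(\xi,\xi)$ and, on $B$,
\begin{equation}\label{Tdef}
  \eta:=\eta_c+\log\frac{\abs{\xi}(0)}{\abs{\xi}},\qquad
  T[G,\Omega]:=\bigl(\rho(\eta)+p(\eta)\bigr)
     \frac{\xi^\flat\otimes\xi^\flat}{\abs{\xi}^2}+p(\eta)G .
\end{equation}
We require $\eta<0$ near $\partial B$ and extend $T$ by zero. A
\emph{rigidly rotating star} with angular velocity $\Omega$ and central
enthalpy $\eta_c$ is such a metric $G$, differing from the Minkowski metric
by an element of $\Xcal^2_{-\tau}$, with $\Ein[G]=8\pi T[G,\Omega]$.

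A \emph{static star} is a spherically symmetric solution $G_0$ of this kind
with $\Omega=0$, that is, a solution of the Tolman--Oppenheimer--Volkoff
equations with finite radius. We take $B$ to contain the star in its
interior and write, in isotropic coordinates,
\begin{equation}
  G_0=-e^{2U_0}dt^2+r^2(ds^2+\gs),
\end{equation}
where the area radius $r$ and the potential $U_0$ depend on $s$. Let $M>0$
be the mass. With $\rho$ and $p$ evaluated on this star we define
\begin{equation}\label{background}
\begin{gathered}
  b:=re^{U_0},\qquad a:=U_0',\qquad \beta:=b'/b,\\
  \sigma:=8\pi pr^2,\qquad \nu:=8\pi(\rho+p)r^2,\qquad
  \mu:=\tfrac12\nu+\sigma .
\end{gathered}
\end{equation}

\subsection*{Rotating stars and sources for the Kerr metric}
Slowly rotating Newtonian stars were constructed by Lichtenstein
\cite{Lich}. In general relativity the basic existence theorem is due to
Heilig \cite{Heilig}, who perturbs a Newtonian star in both $\Omega$ and
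the inverse speed of light. The later constructions of Makino \cite{Makino}
for fluids, of Andersson, Beig, and Schmidt \cite{ABS} for elastic bodies,
and of Andr\'easson, Kunze, and Rein \cite{AKR} for collisionless matter
also need the field to be weak. For strong fields the standard tool is the
formal expansion in $\Omega$ of Hartle and Thorne \cite{Hartle,HT}.
K\"unzle and Savage \cite{KS} studied the linearized problem, and Mars,
Reina, and Vera \cite{MRV} proved existence and uniqueness for the
perturbation equations through second order. To our knowledge it has
remained open whether these perturbations come from exact solutions. (The
exterior vacuum problem with prescribed boundary data has been solved near
flat and Schwarzschild spheres in \cite{An,Ell}.)

The search for a perfect fluid source of the Kerr metric is nearly as old
as the metric itself; see \cite{Kras} for the early history. The Kerr
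metric of mass $M$ and angular momentum $J$ has quadrupole moment $J^2/M$,
with the convention that oblate bodies have positive moment. Larger values
have been found for rigidly rotating fluids in numerical integrations of
Hartle's equations \cite{HT,CM,BF}, and weak-field polytropes were excluded
as sources in \cite{MMR}. On numerical evidence Filter and Kleinw\"achter
\cite{FK} conjectured that every multipole moment of a rigidly rotating
fluid body is at least as large, in absolute value, as its Kerr
counterpart. We know of no earlier proof of the quadrupole inequality for
general equations of state in strong fields, even to leading order in
$\Omega$.

\subsection*{Results}
Two linear equations on the static star enter the statement. Let $\varpi$
be the bounded solution of Hartle's frame-dragging equation
\begin{equation}\label{drag}
  \left(\frac{r^4\varpi'}{b}\right)'=\frac{2\nu r^4\varpi}{b},
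  \qquad \lim_{s\to\infty}\varpi=1,
  \qquad\text{and set}\qquad
  w:=\frac{r^2\varpi}{b},\quad k:=\frac{r^2\varpi'}{b}.
\end{equation}
Outside the star $\varpi=1-2I/r^3$, where $I>0$ is the moment of inertia.
Let $z$ be the solution of
\begin{equation}\label{tidal}
  z''=\left(\frac{2\mu}{a}-3\beta\right)z'+4z
\end{equation}
that is bounded as $s\to-\infty$ and satisfies $z/r\to1$ as $s\to\infty$.
We will see that both functions are well defined.

\begin{theorem}[Existence and quadrupole estimate]\label{mainthm}
Let $G_0$ be any static star whose equation of state satisfies \eqref{eos}.
There exist $\Omega_0>0$ and a neighborhood $\Ucal$ of $G_0$ in
$G_0+\Xcal^2_{-\tau}$ with the following properties.
\begin{enumerate}[(i)]
\item For $\abs{\Omega}<\Omega_0$ there is a rigidly rotating star
$G_\Omega\in\Ucal$ with angular velocity $\Omega$ and the same central
enthalpy as $G_0$. It is of class $C^2$, its fluid region is diffeomorphic
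to a ball, and every other such star in $\Ucal$ is isometric to it.
\item There are $h_1,h_2\in\Xcal^2_{-\tau}$ such that
$G_\Omega=G_0+\Omega h_1+\Omega^2h_2+o(\Omega^2)$ in $\Xcal^2_{-\tau}$. The
angular momentum of $G_\Omega$ is $I\Omega+o(\Omega)$.
\item Let $Q\Omega^2$ be the Hartle--Thorne quadrupole moment of this
expansion, as defined in \eqref{Qdef}. Then
\begin{equation}\label{Qformula}
  Q-\frac{I^2}{M}
  =\frac{2M}{5}\int_{-\infty}^{\infty}
     \left(E_1z'+E_2z\right)\frac{b}{a^2}\,ds>0,
\end{equation}
where
\begin{equation}\label{E1E2}
\begin{aligned}
  E_1&:=\tfrac19\,\nu w\,(3\beta w+k)\qquad\text{and}\\
  E_2&:=\tfrac19\left[\mu\,\frac{\beta+a}{a}\,k^2
        -2\nu(\beta+2a)kw+3\nu(1+2a^2)w^2\right].
\end{aligned}
\end{equation}
The integrand is positive inside the star and vanishes outside.
\end{enumerate}
\end{theorem}

Nothing is assumed about the compactness or stability of $G_0$, or about
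the derivative of the mass along the static family. Item (iii) proves the
quadrupole case of the conjecture of \cite{FK} to leading order in
$\Omega$, and it leads to the following statement about the exact
solutions.

\begin{cor}[Slowly rotating stars are not Kerr sources]\label{kerrcor}
After decreasing $\Omega_0$, for $0<\abs{\Omega}<\Omega_0$ the vacuum
region of $G_\Omega$ is not isometric to a region of any Kerr spacetime.
\end{cor}

The method is adapted from Wiygul's computation \cite{Wiygul} of the mass
of static vacuum extensions of nearly round Bartnik data. There the
linearized static equations are reduced, modulo diffeomorphisms, to one
scalar equation. The inhomogeneous problem is solved up to a Lie derivative
of the metric, which the Bianchi identity then controls. Most importantly,
the quadratic term of the mass is obtained as an integral of first-order
quantities, so that the second-order correction never has to be found. We
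follow the same three steps, with a strong-field star in place of Euclidean
space and the quadrupole moment in place of the mass. The second-order
equations \eqref{hartle} below are those of Hartle \cite{Hartle}, and the
absence of static deformations of degree $\ell\geq2$ is known
\cite{Hartle,KS,MRV}. We derive both in the form we need. The positivity in
\eqref{Qformula} comes from extending the Kerr perturbation into the star
in a suitable way and applying Buchdahl's bound \cite{Buchdahl}.

\begin{remark}[Weak and strong fields]
In the Newtonian limit $E_1=E_2=\frac13\nu w^2$. For a homogeneous ball of
radius $R$ the formula \eqref{Qformula} then formally gives $Q=R^5/2$, the
value for a slowly rotating Maclaurin spheroid. In strong fields there is
little room in the inequality. For homogeneous stars near the Buchdahl
limit the ratio $QM/I^2$ computed in \cite{CM} is within one percent of
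$1$.
\end{remark}

\begin{remark}[Scope]
We do not treat rapid or differential rotation, so the Kerr source problem
and the conjecture of \cite{FK} remain open in full generality. Hypothesis
\eqref{eos} also excludes a density that is not Lipschitz in $\eta$, such
as one that jumps at the surface.
\end{remark}

\subsection*{Outline}
In Section \ref{linsec} we fix a gauge and prove that the linearized system
is invertible at every static star. In Section \ref{exsec} we construct the
rotating stars, and in Section \ref{secondsec} we expand them to second
order. Section \ref{quadsec} contains the quadrupole estimate, which
completes the proof of Theorem \ref{mainthm}, and Section \ref{kerrsec}
contains the proof of Corollary \ref{kerrcor}. Appendix \ref{redapp}
records the curvature identities behind the reduced field equations.
Appendix \ref{buchapp} proves the bounds on static stars used in Section
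\ref{quadsec}.

\section{The Einstein--Euler system and its linearization}\label{linsec}

Away from the axis an invariant metric near $G_0$ takes the form
\begin{equation}\label{form}
  G=-e^{2U}dt^2+e^{-2U}\left(\bar\gamma+W^2(d\phi-\omega\,dt)^2\right),
  \qquad \gamma:=\bar\gamma+W^2d\phi^2,
\end{equation}
where $\bar\gamma$ is a metric on a meridian half-plane. Since
$e^{-2U}=-G^{tt}$ and $e^{-2U}\gamma$ is the metric induced on $\{t=0\}$,
both $U$ and $\gamma$ are smooth functions of the Cartesian components of
$G$. The fluid has speed $\zeta:=We^{-2U}(\Omega-\omega)$, and
$\abs{\xi}^2=e^{2U}(1-\zeta^2)$. By Appendix \ref{redapp} the field
equations imply
\begin{align}
  \Ric[\gamma]-2\,dU^2+16\pi pe^{-2U}\gamma
  &=-\tfrac12W^2e^{-4U}\left(d\omega^2+\abs{d\omega}_\gamma^2\bar\gamma\right)
    -\frac{8\pi(\rho+p)e^{-2U}\zeta^2}{1-\zeta^2}\,\bar\gamma,
    \label{ricci}\\
  \div_\gamma\left(W^2e^{-4U}d\omega\right)
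  &=-16\pi(\rho+p)W^2e^{-6U}\,\frac{\Omega-\omega}{1-\zeta^2}.
    \label{omega}
\end{align}

For the static star $\gamma_0=b^2(ds^2+\gs)$, and we have in addition
$\Delta_{\gamma_0}U_0=\mu/b^2$. Hence
\begin{equation}\label{tov}
  \beta^2=1+a^2+\sigma,\qquad \beta'=\sigma-a^2,\qquad a'=\mu-a\beta .
\end{equation}
In particular $(ba)'=b\mu$, so $a>0$ everywhere, and the enthalpy
$\eta_0$ of the static star decreases strictly in $s$. As $s\to-\infty$,
\begin{equation}\label{center}
  b\asymp e^s,\qquad a\asymp e^{2s},\qquad
  \beta=1+O(e^s),\qquad \mu/a=3+O(e^s),
\end{equation}
while outside the star
\begin{equation}\label{outside}
  b^2=r(r-2M),\qquad r'=b,\qquad a=M/b,\qquad \beta=(r-M)/b .
\end{equation}
In isotropic coordinates the static equations are Poisson equations with
Lipschitz sources, so $G_0\in W^{3,q}_{loc}$.

To fix the gauge we consider, for $(h,\Omega)$ near $(0,0)$ in
$\Xcal^2_{-\tau}\times\R$ and with $G:=G_0+h$, the operator
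\begin{equation}\label{Fdef}
  \Fcal(h,\Omega):=\Ein[G]-8\pi T[G,\Omega]+\Kcal_G\div_{G_0}h
  \ \in\ \Xcal^0_{-2-\tau}.
\end{equation}
This is a variant of DeTurck's device \cite{DeTurck}, chosen so that the
gauge term will satisfy a coercive equation whatever the sign of the Ricci
curvature.

\begin{lemma}[Differentiability and the Bianchi identity]\label{difflemma}
\leavevmode
\begin{enumerate}[(i)]
\item There are a bounded linear map
$\Pcal:\Xcal^2_{-\tau}\to\Xcal^0_{-2-\tau}$ and a tensor $F_1$ such that
the Lipschitz constant of $\Fcal(h,\Omega)-\Pcal h-\Omega F_1$ on the ball
of radius $\epsilon$ about $(0,0)$ tends to $0$ with $\epsilon$.
\item For all $(h,\Omega)$ near $(0,0)$ the tensor
$\Ein[G]-8\pi T[G,\Omega]$ is weakly $G$-divergence-free.
\end{enumerate}
\end{lemma}

\begin{proof}
The geometric terms in \eqref{Fdef} depend smoothly on $h$, the enthalpy
$\eta\in C^0(\overline B)$ depends smoothly on $(h,\Omega)$, and $p$ is
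$C^1$. So for (i) only the map $\eta\mapsto\rho(\eta)$ from $C^0$ to $L^q$
needs attention. If $\eta_1,\eta_2\to\eta_0$ uniformly, the difference
quotient $(\rho(\eta_1)-\rho(\eta_2))/(\eta_1-\eta_2)$ stays bounded and
converges to $\frac{d\rho}{d\eta}(\eta_0)$ off the sphere $\{\eta_0=0\}$.
It therefore converges in $L^q$, which proves (i).

For (ii), the weak Bianchi identity holds for $W^{2,q}$ metrics by
approximation. Since $\xi$ is a Killing field and $\eta$ is constant along
it, $\div_GT=(\rho+p)\,d\log\abs{\xi}+dp
=(\rho+p)\,d(\log\abs{\xi}+\eta)=0$.
\end{proof}

We will use the following facts about elliptic systems on $\R^3$
\cite{LM}. Let $A_\infty$ be elliptic, homogeneous of order two, and with
constant coefficients. As a map $\Xcal^{j+2}_\kappa\to\Xcal^j_{\kappa-2}$
it is an isomorphism for $-1<\kappa<0$. For $0<\kappa<1$ it is onto, and
its kernel consists of constants. For the same weights an elliptic system
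asymptotic to $A_\infty$ is Fredholm. These results are stated without
symmetry, and they pass to invariant fields by averaging. Note that an
invariant vector field has no $\partial_t$ or $\partial_\phi$ component,
and that the only constant one is zero.

\begin{lemma}[The gauge operator]\label{gaugelemma}
\leavevmode
\begin{enumerate}[(i)]
\item If $G$ is close enough to $G_0$ in $\Xcal^2_{-\tau}$, and a $1$-form
$\chi\in\Xcal^1_{-\tau}$ is a weak solution of $\div_G\Kcal_G\chi=0$, then
$\chi=0$.
\item The map $\div_{G_0}\Kcal_{G_0}:\Xcal^3_{1-\tau}\to\Xcal^1_{-1-\tau}$
is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $X:=\chi^\sharp$. As $\tau>1/2$, both $\partial X$ and $X/(1+\abs{x})$
are square integrable, so we may test the equation with $\chi$ and obtain
$\int\abs{\Kcal_G\chi}_G^2\sqrt{\abs{G}}\,dx=0$. When $G=G_0$ the tensor
$\Kcal_G\chi$ has no mixed time-space components, so the integrand is a sum
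of squares. The spatial metric of $G_0$ is uniformly conformal to the
Euclidean metric $\delta$, and therefore the integral is bounded below by a
positive multiple of
\[
  \int\abs{(L_X\delta)^\circ}^2
  =2\int\abs{\partial X}^2+\tfrac23\int(\div X)^2 .
\]
By Hardy's inequality such a bound persists for $G$ near $G_0$. This proves
(i).

The operator in (ii) is asymptotic to its Minkowski counterpart $A_\infty$,
which is an isomorphism on invariant fields. Linear interpolation between
the two metrics shows that it has index zero. If $X$ lies in its kernel,
then $A_\infty X\in\Xcal^0_{-2-\tau}$, since $G_0$ approaches the Minkowski
metric at the rate $\abs{x}^{-1}$. Thus $X$ is the sum of an element of
$\Xcal^2_{-\tau}$ and an invariant constant, and (i) gives $X=0$.
\end{proof}

The next lemma reduces the linearization of \eqref{ricci} to ordinary
differential equations. We allow a source so that the lemma can be used
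again at second order. Variations are denoted by dots.

\begin{lemma}[Analysis of the radial system]\label{radial}
Let $\ell\geq2$ be even, let $Y:=P_\ell(\cos\theta)$ be the Legendre
polynomial, and set $\lambda:=(\ell-1)(\ell+2)$. Suppose that
$(\dot U,\dot\gamma)\in\Xcal^2_{-\tau}$ has degree $\ell$, and that the
corresponding variation of the left side of \eqref{ricci}, computed with
$\dot\eta=-\dot U$, equals
\[
  Y\left(\Sigma_1\,ds^2+\Sigma_2\,\gs\right)+\Sigma_3\,(\nabla^2Y)^\circ,
\]
where the $\Sigma_i$ are continuous functions of $s$ and $\nabla$ is the
connection of $\gs$.
\begin{enumerate}[(i)]
\item There is an invariant vector field $X$, of class $W^{1,q}_{loc}$ away
from the origin, such that $\abs{X}\leq C\min\{\abs{x},\abs{x}^{1-\tau}\}$
and
\begin{equation}\label{RW}
  \dot U-XU_0=uY,\qquad
  \dot\gamma-L_X\gamma_0=2b^2Y\left(n\,ds^2+v\,\gs\right).
\end{equation}
Here $u,v,n$ depend only on $s$. The functions $u$ and $v$ are continuous
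and bounded and tend to $0$ as $s\to\infty$.
\item With $y:=2au$ we have
\begin{equation}\label{odesys}
  n=-\Sigma_3,\qquad v'=-y+\beta n,\qquad
  y'=\left(\frac{2\mu}{a}-3\beta\right)y-\lambda v+2a^2n
     -\frac{\Sigma_1}{2}+\Sigma_2 .
\end{equation}
\item The solutions of $z''=(2\mu/a-3\beta)z'+\lambda z$ that are bounded
as $s\to-\infty$ are the multiples of one solution $z_\ell$. It satisfies
$z_\ell,z_\ell'>0$ everywhere, and $z_\ell,z_\ell'=O(e^{(\ell+2)s})$ as
$s\to-\infty$.
\item If all the $\Sigma_i$ vanish, then $u=v=n=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By invariance
\[
  \dot\gamma=b^2\left[2n_0Y\,ds^2+f\,(ds\otimes dY+dY\otimes ds)
   +2v_0Y\gs+2g\,(\nabla^2Y)^\circ\right].
\]
The coefficients are functions of $s$ of class $W^{2,q}_{loc}$. They and
their first derivatives are bounded, and are $O(e^{-\tau s})$ as
$s\to\infty$. The field $X:=(f-g')Y\partial_s+g\nabla Y$ removes $f$ and
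$g$, which gives (i). This is the Regge--Wheeler gauge \cite{RW}. The
variation of the left side of \eqref{ricci} along a Lie derivative
vanishes, because that side is zero on the static star. By approximation
this holds for our $X$ in the sense of distributions, so we may compute
with \eqref{RW}.

In a metric $b^2[(1+nY)^2ds^2+(1+vY)^2\gs]$ the level spheres of $s$ are
umbilic. To first order their mean and Gauss curvatures are
\[
  H=\frac2b\left[\beta+(v'-\beta n)Y\right],\qquad
  K=\frac{1+\lambda vY}{b^2}.
\]
The trace-free tangential part of the Ricci tensor is
$-n(\nabla^2Y)^\circ$, whence $n=-\Sigma_3$. By the Codazzi equation the
mixed components give $-(v'-\beta n)=2au$. By the Gauss equation the
normal-normal component of the Einstein tensor of $\gamma$ is $H^2/4-K$.
Since $8\pi b^2pe^{-2U}$ has variation $-2\mu uY$, that component gives
\[
  2\beta(v'-\beta n)-\lambda v
  =2a(u'-an)-2\mu u+\tfrac12\Sigma_1-\Sigma_2 .
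\]
Substituting $v'-\beta n=-y$ and $2au'=y'-(\mu/a-\beta)y$ we obtain (ii).
In particular $v$ and $y$ are $C^1$.

By \eqref{center} the equation in (iii) differs from $z''=3z'+\lambda z$ by
a term with coefficient $O(e^s)$ as $s\to-\infty$. It therefore has
solutions asymptotic, together with their derivatives, to $e^{(\ell+2)s}$
and $e^{(1-\ell)s}$. Let $z_\ell$ be the first of these. By \eqref{tov}
\begin{equation}\label{weight}
  \left(\frac{b}{a^2}\right)'=\left(3\beta-\frac{2\mu}{a}\right)\frac{b}{a^2},
  \qquad\text{so that}\qquad
  \left(\frac{b}{a^2}\,z_\ell'\right)'=\lambda\,\frac{b}{a^2}\,z_\ell .
\end{equation}
Hence $z_\ell$ and $z_\ell'$ remain positive, which proves (iii). In the
situation of (iv) we have $n=0$, and $v$ is a multiple of $z_\ell$ that
tends to $0$ at infinity. Thus $v=0$, and then $u=0$ because $a>0$.
\end{proof}

\begin{prop}[Invertibility of the linearized system]\label{invert}
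The operator $\Pcal$ is an isomorphism. It preserves degree, and it
preserves parity under $t\mapsto-t$.
\end{prop}

\begin{proof}
The second assertion follows from the symmetries of $G_0$. The variation of
$T$ is a compact operator, so up to a compact term $\Pcal$ is the sum of
the linearized Einstein operator and $\Kcal_{G_0}\div_{G_0}$. Let $e$ be a
unit spatial covector and $\Pi:=G_0-e\otimes e$. The symbol of the first
operator at $e$ annihilates the tensors $e\odot\chi$. On tensors orthogonal
to $e$ it is a nonzero multiple of $h\mapsto h-(\tr h)\Pi$, which is
invertible because $\Pi$ has rank $3$. The symbol of the second operator
annihilates the tensors orthogonal to $e$ and is invertible on the tensors
$e\odot\chi$. So the sum is elliptic. The same is true for every convex
combination of $G_0$ and the Minkowski metric, and therefore $\Pcal$ is
Fredholm of index zero.

Suppose $\Pcal h=0$. Differentiating Lemma \ref{difflemma}(ii) at $G_0$ and
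applying Lemma \ref{gaugelemma}(i), we find that $\div_{G_0}h=0$. Thus $h$
solves the linearized Einstein--Euler equations with $\dot\Omega=0$. We may
assume that $h$ is either odd in $t$, or even and of a single degree
$\ell$. In the latter case $\ell$ is even by invariance.

If $h$ is odd, it is a variation $\dot\omega$ of $\omega$ alone, and
\eqref{omega} gives
\[
  \div_{\gamma_0}\left(W^2e^{-4U_0}d\dot\omega\right)
  =16\pi(\rho+p)W^2e^{-6U_0}\dot\omega .
\]
The quantities $W\dot\omega$ and $W\abs{d\dot\omega}$ measure the variation
of the shift vector and of its symmetrized derivative. They are bounded,
and they decay like $\abs{x}^{-\tau}$ and $\abs{x}^{-1-\tau}$. Multiplying
by $\dot\omega$ and integrating by parts therefore produces no boundary
term at the axis or at infinity, and we get $\dot\omega=0$.

If $h$ is even and $\ell\geq2$, then $\dot U$ vanishes at the origin, so
$\dot\eta=-\dot U$. Lemma \ref{radial} then shows that $h=L_XG_0$.

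If $\ell=0$, we subtract $L_XG_0$ for the radial field $X$ that makes the
variation of $r$ vanish. This field obeys the bound in Lemma
\ref{radial}(i). What remains solves the linearization of
\[
  \frac{dm}{dr}=4\pi r^2\rho,\qquad
  \frac{dU}{dr}=\frac{m+4\pi r^3p}{r(r-2m)},
\]
where $m$ is the mass function, $\dot m\to0$ at the center, and
$\dot\eta=\dot U(0)-\dot U$. On bounded intervals we deduce first that
$\abs{\dot m(r)}\leq Cr^3\sup_{[0,r]}\abs{\dot\eta}$ and then that
$\abs{d\dot\eta/dr}\leq Cr\sup_{[0,r]}\abs{\dot\eta}$. Since
$\dot\eta(0)=0$, Gronwall's inequality gives $\dot\eta=\dot m=0$, and
$\dot U=0$ follows from its decay. Again $h=L_XG_0$.

In both even cases $X$ is bounded near the origin, so $h=L_XG_0$ holds on
all of $\R^3$. Korn's inequality, together with the identity expressing
$\partial^2X$ through derivatives of the symmetric part of $\partial X$,
now gives $X\in\Xcal^3_{1-\tau}$. As $\div_{G_0}h=0$, Lemma
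\ref{gaugelemma}(ii) forces $X=0$.
\end{proof}

\section{Construction of the rotating stars}\label{exsec}

By Lemma \ref{difflemma}(i) and Proposition \ref{invert}, for small
$\abs{\Omega}$ the map $h\mapsto h-\Pcal^{-1}\Fcal(h,\Omega)$ is a
contraction of a fixed small ball in $\Xcal^2_{-\tau}$. That ball therefore
contains exactly one solution $h=h(\Omega)$ of $\Fcal(h,\Omega)=0$, and
\begin{equation}\label{hsmall}
  \norm{h(\Omega)}_{2,-\tau}=O(\abs{\Omega}).
\end{equation}
Set $G_\Omega:=G_0+h(\Omega)$ and $\chi:=\div_{G_0}h(\Omega)$. By Lemma
\ref{difflemma}(ii) we have $\div_{G_\Omega}\Kcal_{G_\Omega}\chi=0$, so
$\chi=0$ by Lemma \ref{gaugelemma}(i). Thus $G_\Omega$ is a rigidly
rotating star. The equation $\Fcal=0$ is an elliptic system whose
coefficients and lower-order terms are H\"older continuous, so $G_\Omega$
is $C^2$ by Schauder theory. Its enthalpy is $C^1$-close to $\eta_0$, of
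which $0$ is a regular value, so $\{\eta>0\}$ is a ball.

For uniqueness we use the slice argument of Ebin \cite{Ebin}. For small
$X\in\Xcal^3_{1-\tau}$ the map $\psi_X(t,x):=(t,x+X(x))$ is a
diffeomorphism commuting with the symmetries. Because $G_0$ has three
derivatives in $L^q_{loc}$ and is Schwarzschild near infinity, the map
\[
  \Xcal^3_{1-\tau}\times\Xcal^2_{-\tau}\to\Xcal^1_{-1-\tau},\qquad
  (X,h)\mapsto\div_{\psi_X^*G_0}(G_0+h),
\]
is $C^1$ near $(0,0)$. Its derivative in $X$ at that point is
$-2\div_{G_0}\Kcal_{G_0}X^\flat$, an isomorphism by Lemma
\ref{gaugelemma}(ii). So every $G$ in a small neighborhood $\Ucal$ of $G_0$
can be pushed forward by some $\psi_X$ to a metric $G_0+\tilde h$ with
$\tilde h$ small and $\div_{G_0}\tilde h=0$. If $G$ is a rigidly rotating
star with angular velocity $\Omega$ and central enthalpy $\eta_c$, then
$\Fcal(\tilde h,\Omega)=0$, and so $\tilde h=h(\Omega)$. After decreasing
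$\Omega_0$ so that $G_\Omega\in\Ucal$, we have proved Theorem
\ref{mainthm}(i).

\section{Solving to second order}\label{secondsec}

Although $\Fcal$ need not be twice differentiable, parity yields an
expansion to second order. Write $h=h^++h^-$ and $\Fcal=\Fcal^++\Fcal^-$
for the decompositions into even and odd parts under $t\mapsto-t$. When
$(h^-,\Omega)$ changes sign, $\Fcal^+$ and $\eta$ are unchanged and
$\Fcal^-$ changes sign. Moreover $\Fcal$ is a smooth expression in $h$ and
$\Omega$, apart from its linear dependence on the Lipschitz functions
$\rho(\eta)$ and $p(\eta)$.

Take $h=h(\Omega)$. By parity and \eqref{hsmall} we have
$\Fcal^+(h^-,\Omega)=O(\Omega^2)$, and Lemma \ref{difflemma}(i) gives
\begin{equation}\label{even}
  0=\Fcal^+(h,\Omega)=\Fcal^+(h^-,\Omega)+\Pcal h^++o(\norm{h^+}_{2,-\tau}).
\end{equation}
Hence $h^+=O(\Omega^2)$. The odd equation then reads
$\Pcal h^-+\Omega F_1=O(\abs{\Omega}^3)$, so
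\[
  h^-=\Omega h_1+O(\abs{\Omega}^3),\qquad h_1:=-\Pcal^{-1}F_1 .
\]
The tensor $F_1$ is a radial multiple of $dt\odot\partial_\phi^\flat$, and
so $h_1$ has degree $1$. It follows, using once more the differentiability
of $\eta\mapsto\rho(\eta)$ at $\eta_0$, that
$\Fcal^+(h^-,\Omega)=\Omega^2F_2+o(\Omega^2)$. Here $F_2$ is quadratic in
$(h_1,\partial_\phi)$ and thus has components only in degrees $0$ and $2$.
By \eqref{even}
\[
  h^+=\Omega^2h_2+o(\Omega^2),\qquad h_2:=-\Pcal^{-1}F_2,
\]
and $h_2$ also has components only in degrees $0$ and $2$.

\subsection*{First order}
Since $h_1$ is odd and of degree $1$, to first order
$\Omega-\omega=\Omega\varpi$ for a bounded function $\varpi$ of $s$ that
tends to $1$ at infinity. With $W=b\sin\theta$ the linearization of
\eqref{omega} is \eqref{drag}. A bounded solution of that equation has
$r^4\varpi'/b\to0$ as $s\to-\infty$. It is therefore determined by its
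limit at the center, it has constant sign, and its absolute value is
nondecreasing. Thus $\varpi$ is unique, and
\begin{equation}\label{kw}
  w>0,\qquad k>0,\qquad k'=2\nu w-2(\beta-a)k,\qquad
  k=O(e^{3s})\text{ as }s\to-\infty .
\end{equation}
Outside the star $\varpi=1-2I/r^3$ and $k=6I/r^2$. The Komar integral over
a fixed sphere in the vacuum region shows that the angular momentum is
$I\Omega+o(\Omega)$. This proves Theorem \ref{mainthm}(ii).

\subsection*{Second order}
As $U$ and $\gamma$ are even in $h^-$, we have
\[
  (U,\gamma)=(U_0,\gamma_0)+\Omega^2(\dot U,\dot\gamma)+o(\Omega^2),
\]
where $(\dot U,\dot\gamma)\in\Xcal^2_{-\tau}$ has components only in
degrees $0$ and $2$. To first order $\zeta=\Omega w\sin\theta$, so
$\dot\eta=\dot U(0)-\dot U+\frac12w^2\sin^2\theta$. We extract the
coefficient of $\Omega^2$ in \eqref{ricci} and move the contribution of
$\frac12w^2\sin^2\theta$ to the right side. Apart from a term of degree $0$
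due to $\dot U(0)$, the resulting source is
\begin{equation}\label{source}
  -\tfrac12\sin^2\theta\left[k^2ds^2+(k^2+2\nu w^2)(ds^2+d\theta^2)
     +2\nu w^2(ds^2+\gs)\right].
\end{equation}
For $Y=P_2(\cos\theta)$ we have
\[
  \sin^2\theta=\tfrac23(1-Y),\qquad
  \sin^2\theta\,d\theta^2=\tfrac13(1-Y)\gs+\tfrac13(\nabla^2Y)^\circ .
\]
The part of \eqref{source} of degree $2$ is therefore of the form required
in Lemma \ref{radial}, with
\[
  \Sigma_3=-\tfrac16(k^2+2\nu w^2),\qquad
  \Sigma_1=-4\Sigma_3,\qquad \Sigma_2=-\Sigma_3+\tfrac23\nu w^2 .
\]
From now on $u,v,n,y$ denote the functions which that lemma associates to
the part of $(\dot U,\dot\gamma)$ of degree $2$. They satisfy
\begin{equation}\label{hartle}
\begin{gathered}
  n=\tfrac16(k^2+2\nu w^2),\qquad v'=-y+\beta n,\\
  y'=\left(\frac{2\mu}{a}-3\beta\right)y-4v+2a^2n-\tfrac16(k^2-2\nu w^2).
\end{gathered}
\end{equation}
Following \cite{HT}, we define $Q$ by the expansion
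\begin{equation}\label{Qdef}
  u=\frac{Q}{r^3}+O(r^{-4})\qquad\text{as }r\to\infty,
\end{equation}
whose validity will be confirmed in the next section.

\section{Quadrupole estimate}\label{quadsec}

We cannot solve \eqref{hartle} inside the star, and we do not need to.
Outside the star a particular solution is
\[
  v=-\frac{I^2}{r^4},\qquad u=\frac{I^2(r+M)}{Mr^4},
\]
which is the one belonging to the Kerr metric \cite{HT}. We extend it to
the interior by expressing it through $k$, $a$, and $\beta$, and we
subtract the extension:
\begin{equation}\label{hats}
  \hat v:=v+\frac{k^2}{36},\qquad
  \hat y:=y-\frac{(\beta+2a)k^2}{18}.
\end{equation}

\begin{lemma}[Equations for the deviation from Kerr]\label{devlemma}
With $E_1$ and $E_2$ as in \eqref{E1E2},
\begin{equation}\label{hatsys}
  \hat v'=-\hat y+E_1,\qquad
  \hat y'=\left(\frac{2\mu}{a}-3\beta\right)\hat y-4\hat v+E_2 .
\end{equation}
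\end{lemma}

\begin{proof}
By \eqref{hartle} and \eqref{kw},
\[
  18(\hat v'+\hat y)
  =3\beta(k^2+2\nu w^2)-(\beta+2a)k^2+k\left(2\nu w-2(\beta-a)k\right)
  =6\beta\nu w^2+2\nu kw,
\]
which is $18E_1$. By \eqref{tov} we have
$(\beta+2a)'=\sigma-a^2+2\mu-2a\beta$. Hence
$18\left[\hat y'-(2\mu/a-3\beta)\hat y+4\hat v\right]$ is a quadratic form
in $(k,w)$ in which $w^2$ has coefficient $6\nu(1+2a^2)$, the product $kw$
has coefficient $-4\nu(\beta+2a)$, and $k^2$ has coefficient
\begin{multline*}
  \left(\frac{2\mu}{a}-3\beta\right)(\beta+2a)+2+6a^2-3
  +4(\beta-a)(\beta+2a)-(\sigma-a^2+2\mu-2a\beta)\\
  =2\mu\,\frac{\beta+a}{a}+(\beta^2-1-a^2-\sigma).
\end{multline*}
The last bracket vanishes by \eqref{tov}, so the form is $18E_2$.
\end{proof}

\subsection*{The integral formula}
Outside the star $E_1=E_2=0$, so $\hat v$ solves \eqref{tidal} there. By
\eqref{outside} and \eqref{weight}, two independent exterior solutions of
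that equation are
\begin{equation}\label{zpm}
  z_+:=r-M\qquad\text{and}\qquad
  z_-:=(r-M)\int_r^\infty
     \frac{d\varrho}{(\varrho-M)^2\varrho^2(\varrho-2M)^2}
  =\frac{1}{5r^4}+O(r^{-5}),
\end{equation}
and their Wronskian is $(b/a^2)(z_+'z_--z_+z_-')=M^{-2}$. Since $z_2$ is
positive and increasing, its $z_+$-component is positive. So a positive
multiple of $z_2$ is the function $z$ of Theorem \ref{mainthm}, and $z-z_+$
is a multiple of $z_-$ outside the star.

Because $\hat v\to0$ at infinity, there is a constant $A$ such that
\begin{equation}\label{Adef}
  \hat v=Az_-\quad\text{and}\quad\hat y=-Az_-'
  \qquad\text{outside the star.}
\end{equation}
Recalling that $u=y/(2a)$, we obtain
\[
  u=\frac{I^2(r+M)}{Mr^4}-\frac{Ab^2}{2M}\frac{dz_-}{dr}.
\]
Thus \eqref{Qdef} holds, with
\begin{equation}\label{QA}
  Q=\frac{I^2}{M}+\frac{2A}{5M}.
\end{equation}

To find $A$, set $\Wcal:=(b/a^2)(z\hat y+z'\hat v)$. By \eqref{tidal},
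\eqref{weight}, and \eqref{hatsys},
\[
  \Wcal'=\frac{b}{a^2}\left(E_1z'+E_2z\right).
\]
As $s\to-\infty$ the functions $\hat v$ and $\hat y$ are bounded,
$b/a^2=O(e^{-3s})$, and $z,z'=O(e^{4s})$, so $\Wcal\to0$. Outside the star
$\Wcal=A/M^2$. Integrating and using \eqref{QA} we arrive at the equality
in \eqref{Qformula}.

\subsection*{Positivity}
The form $E_2$ may be indefinite, and the following bound on $z'$ lets us
compensate with $E_1$.

\begin{lemma}[Growth of the tidal solution]\label{growth}
We have $\beta z'\geq z$ everywhere.
\end{lemma}

\begin{proof}
By \eqref{tidal} and \eqref{tov},
\[
  \left[b^4(\beta z'-z)\right]'
  =b^4\left(\beta^2+\sigma-a^2-1+\frac{2\mu\beta}{a}\right)z'
  =2b^4\left(\sigma+\frac{\mu\beta}{a}\right)z'\geq0,
\]
and $b^4(\beta z'-z)\to0$ as $s\to-\infty$.
\end{proof}

Since $E_1\geq0$ by \eqref{kw}, the lemma gives
\begin{equation}\label{qform}
  E_1z'+E_2z\geq\frac{z}{9}\left[\mu\,\frac{\beta+a}{a}\,k^2
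   -\nu\left(2\beta+4a-\frac1\beta\right)kw+6\nu(1+a^2)w^2\right].
\end{equation}
Inside the star $\nu>0$, so the bracket is a positive definite form in
$(k,w)$ provided that
\begin{equation}\label{disc}
  \nu a\left(2\beta+4a-\frac1\beta\right)^2<24\mu(1+a^2)(\beta+a).
\end{equation}
According to Lemma \ref{buchlemma}, inside the star
\[
  \nu\leq2(1+a^2),\qquad 1\leq\beta<3,\qquad \vartheta:=a/\beta<4/5 .
\]
The first of these bounds yields
\[
  2\mu(1+a^2)=(\nu+2\sigma)(1+a^2)\geq\nu(1+a^2+\sigma)=\nu\beta^2 .
\]
Hence \eqref{disc} follows from
$\frac{\vartheta}{1+\vartheta}(2+4\vartheta-\beta^{-2})^2<12$. The other
two bounds give
$0<2+4\vartheta-\beta^{-2}<\frac{26}{5}-\frac19<\frac{51}{10}$, and so
\[
  \frac{\vartheta}{1+\vartheta}\left(2+4\vartheta-\beta^{-2}\right)^2
  <\frac49\left(\frac{51}{10}\right)^2=11.56<12 .
\]
As $w>0$ and $z>0$, the integrand in \eqref{Qformula} is positive inside
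the star. Thus $A>0$, and Theorem \ref{mainthm} is proved.

\section{Application to the Kerr metric}\label{kerrsec}

To pass from the expansion to the exact solutions we use a scalar that is
constant in the Schwarzschild metric, so that its variation does not depend
on the gauge. In the vacuum region, in the notation of \eqref{form}, let
\begin{equation}
  \Phi:=\frac{\abs{dU}_\gamma^2}{\sinh^4U}
       =4\abs{d\left(\frac{1}{1-e^{2U}}\right)}_\gamma^2 .
\end{equation}
Both $U$ and $\Phi$ are determined by the spacetime metric and its two
Killing fields. Indeed $-e^{2U}$ is the squared length of the part of
$\partial_t$ orthogonal to $\partial_\phi$, and
$\abs{dU}^2_\gamma=e^{-2U}G(dU,dU)$. For $G_0$ we have $\sinh U_0=-a$ and
$\coth U_0=-\beta/a$ by \eqref{outside}, so $\Phi=M^{-2}$.

Fix a sphere of large area radius $r$ in the static exterior, and let $U_*$
be the value of $U_0$ on it. We will compare the oscillation of $\Phi$ on
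the nearby surface $\{U=U_*\}$ in $G_\Omega$ with the corresponding
oscillation in the Kerr metric.

For $G_\Omega$ the expansion of $(U,\gamma)$ holds in $C^1$, and it gives
\[
  M^2\Phi=1+\Omega^2\left(\Phi_0(s)+\Phi_2(s)P_2(\cos\theta)\right)
          +o(\Omega^2)
\]
with $\Phi_0$ and $\Phi_2$ continuous. We may compute $\Phi_2$ in the gauge
\eqref{RW}. Using \eqref{hartle} with $\mu=\nu=0$, and then \eqref{hats},
we find
\[
  \Phi_2=\frac{2u'}{a}-2n+\frac{4\beta u}{a}
        =\frac{y'+3\beta y}{a^2}-2n
        =-\frac{4v+k^2/6}{a^2}
        =-\frac{b^2}{M^2}\left(4\hat v+\frac{2I^2}{r^4}\right).
\]
Since $P_2(\cos\theta)$ has oscillation $3/2$, by \eqref{Adef}
\begin{equation}\label{oscstar}
  \operatorname*{osc}_{\{U=U_*\}}\Phi
  =\frac{b^2}{M^4}\left(\frac{3I^2}{r^4}+6Az_-(r)\right)\Omega^2+o(\Omega^2).
\end{equation}

For the Kerr metric of mass $m$ and angular momentum $m\alpha$, in
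Boyer--Lindquist coordinates $(\varrho,\theta)$, we have up to errors
$O(\alpha^4)$
\[
  \frac{2m}{1-e^{2U}}=\varrho+\frac{\alpha^2\cos^2\theta}{\varrho}
      +\frac{2m\alpha^2\sin^2\theta}{\varrho^2},\qquad
  \gamma_{\varrho\varrho}=1-\frac{\alpha^2\sin^2\theta}{\varrho^2}
      \left(1+\frac{2m}{\varrho}\right),
\]
and therefore
\begin{equation}\label{Phikerr}
  m^2\Phi=1+\frac{\alpha^2}{\varrho^2}
   \left[\left(1-\frac{6m}{\varrho}\right)\sin^2\theta-2\cos^2\theta\right]
   +O(\alpha^4).
\end{equation}

Suppose now that the vacuum region of $G_\Omega$ is isometric to a region
of a Kerr spacetime for a sequence of nonzero $\Omega$ tending to $0$. Up
to sign, the isometry takes $\partial_t$ to the Killing field whose squared
length tends to $-1$ at infinity, and it takes $\partial_\phi$ to the axial
Killing field. Comparison of the Komar integrals shows that $m\to M$ and
$m\abs{\alpha}=I\abs{\Omega}+o(\Omega)$. On $\{U=U_*\}$ we then have
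$\varrho\to r$, and \eqref{Phikerr} gives
\[
  \operatorname*{osc}_{\{U=U_*\}}\Phi
  =\frac{3\alpha^2(r-2M)}{M^2r^3}+o(\Omega^2)
  =\frac{b^2}{M^4}\,\frac{3I^2}{r^4}\,\Omega^2+o(\Omega^2).
\]
This contradicts \eqref{oscstar}, because $A>0$ and $z_->0$. Corollary
\ref{kerrcor} follows.

\appendix

\section{The reduced field equations}\label{redapp}

The identities in this appendix are standard; compare \cite{BW}. Write the
metric \eqref{form} as
\[
  G=-N^2dt^2+L^2(d\phi-\omega\,dt)^2+\bar g,\qquad
  N=e^U,\quad L=We^{-U},\quad \bar g=e^{-2U}\bar\gamma,
\]
and set
\[
  g:=\bar g+L^2d\phi^2,\qquad
  e_0:=N^{-1}(\partial_t+\omega\partial_\phi),\qquad
  e_\phi:=L^{-1}\partial_\phi,\qquad
  \Theta:=\frac{L^2}{2N^2}.
\]
Let $S$ be the Ricci tensor of the static metric $-N^2dt^2+g$, and let
$S_{00}$ be its value on the unit normal to the slices. Since
$g=e^{-2U}\gamma$, the formulas for a warped product and for a conformal
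change give
\begin{equation}\label{static}
  S_{00}=e^{2U}\Delta_\gamma U,\qquad
  S|_{\R^3}-S_{00}\,g=\Ric[\gamma]-2\,dU^2 .
\end{equation}
The Ricci tensor of $G$ is related to $S$ by
\begin{equation}\label{shift}
\begin{gathered}
  \Ric(e_0,e_0)=S_{00}-\Theta\abs{d\omega}_{\bar g}^2,\qquad
  \Ric(e_\phi,e_\phi)=S(e_\phi,e_\phi)-\Theta\abs{d\omega}_{\bar g}^2,\\
  \Ric=S+\Theta\,d\omega^2\ \text{ on meridian vectors},\qquad
  \Ric(e_0,e_\phi)=\frac{1}{2L^2}\div_{\bar g}\left(L^3N^{-1}d\omega\right).
\end{gathered}
\end{equation}
Combining these,
\[
  \Ric[\gamma]-2\,dU^2
  =\Ric|_{\R^3}-\Ric(e_0,e_0)\,g
   -\Theta\left(d\omega^2+\abs{d\omega}_{\bar g}^2\,\bar g\right).
\]
The fluid velocity is $(1-\zeta^2)^{-1/2}(e_0+\zeta e_\phi)$, so the field
equations give
\[
  \Ric|_{\R^3}-\Ric(e_0,e_0)\,g
  =-16\pi p\,g-\frac{8\pi(\rho+p)\zeta^2}{1-\zeta^2}\,\bar g,\qquad
  \Ric(e_0,e_\phi)=-\frac{8\pi(\rho+p)\zeta}{1-\zeta^2}.
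\]
These yield \eqref{ricci} and \eqref{omega}. For the static star
$S_{00}=4\pi(\rho+3p)$, so \eqref{static} also gives
$\Delta_{\gamma_0}U_0=\mu/b^2$.

\section{Bounds for static stars}\label{buchapp}

The last two bounds below are forms of Buchdahl's inequality
\cite{Buchdahl}, valid at every radius. We include a proof in our notation.

\begin{lemma}[Buchdahl bounds]\label{buchlemma}
Inside a static star we have $\nu\leq2(1+a^2)$, $1\leq\beta<3$, and
$a<\frac45\beta$.
\end{lemma}

\begin{proof}
Put $\Gamma:=\beta-a=r'/r=\sqrt{1-2m/r}\in(0,1]$, where $m$ is the mass
function. By \eqref{tov},
\begin{equation}\label{Gamma}
  \sigma=\Gamma^2+2a\Gamma-1,\qquad \Gamma'=a\Gamma-\tfrac12\nu .
\end{equation}
The density is nonincreasing in $r$ by \eqref{eos}, so
$8\pi\rho r^2\leq6m/r=3(1-\Gamma^2)$. Hence
\begin{equation}\label{nubound}
  \nu\leq3(1-\Gamma^2)+\sigma=2-2\Gamma^2+2a\Gamma\leq2+\tfrac12a^2,
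\end{equation}
which proves the first claim.

Next let $f:=1+\Gamma-a$, so that $f\to2$ at the center. By \eqref{tov},
\eqref{Gamma}, and \eqref{nubound},
\[
  f'=a^2+2a\Gamma-\nu-\sigma\geq(a-\Gamma)^2-1=f^2-2f\geq-2f .
\]
Thus $f$ stays positive, that is, $a<1+\Gamma$. Together with
$\sigma\geq0$ this gives $3\Gamma^2+2\Gamma-1>0$, so $\Gamma>1/3$ and
$a<4\Gamma=4(\beta-a)$. Finally $\beta=a+\Gamma<1+2\Gamma\leq3$, and
$\beta\geq1$ by \eqref{tov}.
\end{proof}

\end{document}
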